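\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Fbar}{\overline{\mathbb F}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\divi}{div}

\begin{document}

\title{Homeomorphisms of projective surfaces over $\Fbar_p$}
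\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine what the Zariski topology remembers about a smooth projective surface over the algebraic closure of a finite field. If the surface has no fibration and finitely many negative curves, its homeomorphism type is given by explicit finite combinatorial data. Otherwise every homeomorphism comes from an isomorphism of perfections. One case is excepted from the second statement, and we know no surface belonging to it: there is no fibration and the negative curves converge to a single irrational ray.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth projective surface over $\Fbar_p$. The reconstruction problem asks how much of a variety can be recovered from its Zariski topological space. In characteristic zero, Koll\'ar, Lieblich, Olsson and Sawin~\cite{KLOS} recover a normal projective variety completely if its dimension is at least four, and already from dimension two if the field is uncountable. Surfaces over $\Fbar_p$ are the standard counterexample to such statements. Wiegand and Krauter~\cite{WK}, following~\cite{Wi}, showed that the homeomorphism type of the plane over $\Fbar_p$ does not even depend on $p$. More generally, the surfaces over these fields on which any two curves meet are all homeomorphic (see~\cite{KLOS}). We have found no classification in the literature for surfaces that contain disjoint curves.

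We show that the answer is governed by the curves that are disjoint from infinitely many others. These are the negative curves and the components of fibres of fibrations, and we call them special. If there are finitely many, then the homeomorphism type of $X$ is equivalent to the incidence pattern of the negative curves together with the list of their negative definite subsets (Theorem~\ref{flexible}). If there are infinitely many, then the topology determines the characteristic and the surface up to purely inseparable morphisms, and every homeomorphism is induced by an isomorphism of perfections (Theorem~\ref{rigid}). No fibration is needed for this. For example, there is an abelian surface that is homeomorphic to the plane, while its blow-up at one point, which has no fibration either, is determined by its topology.

The classification falls short of being complete in one case. Theorem~\ref{rigid} excludes the surfaces without fibrations whose negative curves are infinite in number and converge to a single irrational ray. We do not know whether such a surface exists. All other smooth projective surfaces over $\Fbar_p$ are covered, for every $p$.

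Both halves rest on the fact that numerically trivial line bundles over $\Fbar_p$ are torsion. In the first half this produces curves with prescribed intersections, and we run the back-and-forth argument of~\cite{Wi,WK}. In the second half it produces rational functions with prescribed zeros and poles. We restrict these to the special curves and apply the Riemann--Hurwitz formula, as in Mason's inequality~\cite{Ma}; compare the use of units in~\cite{CZ}. The inseparable case leads to towers of foliations in the sense of Ekedahl~\cite{Ek}. The plan of first proving that pencils correspond to pencils is taken from~\cite{KLOS}.

Section~\ref{nota} fixes conventions and Section~\ref{special} describes the special curves. Section~\ref{finite} classifies the surfaces having finitely many of them. Sections~\ref{counting} and~\ref{insep} prepare for Section~\ref{infinite}, which treats the surfaces having infinitely many. The abelian example is in Section~\ref{example}.

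\section{Notation}\label{nota}

A \emph{surface} is a smooth connected projective surface over the algebraic closure $k$ of a finite field. Different surfaces may have different characteristics. A \emph{curve} is an integral closed curve, a \emph{point} is a closed point, and \emph{almost all} means all but finitely many. Each surface $X$ is embedded by a fixed very ample divisor $H$, and $\deg C=H\cdot C$. We write $\rho(X)$ for the Picard number.

A curve $C$ is \emph{negative} if $C^2<0$. A finite set of curves is \emph{negative definite} if its intersection matrix is so; this includes the empty set. A \emph{fibration} is a morphism $f\colon X\to B$ onto a smooth curve with $f_*\cO_X=\cO_B$. Almost all of its fibres are integral~\cite[Corollary~7.3]{Ba}.

A homeomorphism of surfaces is the same as a pair of bijections, on points and on curves, that preserve incidence. The \emph{perfection} of $X$ is the scheme with the same underlying space and with structure sheaf $\bigcup_e\cO_X^{1/p^e}$. We call a homeomorphism \emph{algebraic} if it is induced by an isomorphism of perfections as abstract schemes. Isomorphisms of ground fields and finite purely inseparable morphisms give algebraic homeomorphisms.

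We use two facts that are particular to these fields (\cite{Ar}, \cite[Lemma~2.16 and Corollary~0.3]{Ke}).
\begin{itemize}
\item[(T)] A numerically trivial line bundle on a projective $k$-scheme is torsion.
\item[(S)] A nef and big divisor on a surface is semiample.
\end{itemize}

Let $\nu\colon\tilde C\to C$ be the normalization of a curve on $X$, and let $g$ be the genus of $\tilde C$. For every point $P$ and every finite set $W\subset C$ we have
\begin{equation}\label{genus}
\mult_PC\,(\mult_PC-1)\le 2p_a(C),\qquad \#\nu^{-1}(W)\le \#W+p_a(C)-g.
\end{equation}
An ideal of $\cO_{X,P}$ containing $\fm_P^c$ cuts on $\tilde C$ a divisor of degree at most $c\mult_PC$.

\section{Special curves}\label{special}

\begin{lemma}\label{fib}
Let $D_1,D_2$ be non-zero effective divisors with disjoint supports and proportional numerical classes. Then there is a fibration whose fibre class is proportional to them.
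\end{lemma}

\begin{proof}
By (T) some positive multiples of $D_1$ and $D_2$ are linearly equivalent. They span a pencil without base points, and we take its Stein factorization.
\end{proof}

\begin{lemma}\label{contract}
For every negative definite set of curves on $X$ there is a birational morphism to a normal projective surface that contracts exactly these curves. In particular infinitely many curves are disjoint from their union.
\end{lemma}

\begin{proof}
Let $N_i$ be the curves, and choose $a_i\in\bQ$ such that $H+\sum a_iN_i$ is orthogonal to all of them. Negative definiteness gives $a_i\ge0$. This divisor is therefore nef and big, and positive on every other curve. Now apply (S).
\end{proof}

\begin{definition}
A curve is \emph{special} if it is disjoint from infinitely many curves.
\end{definition}

Homeomorphisms preserve special curves. To describe them we use the following observation. If a finite set of curves is not negative definite, then it supports a non-zero effective divisor of non-negative square. Indeed $(D_+-D_-)^2\le D_+^2+D_-^2$ for effective divisors without common components.

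\begin{lemma}\label{describe}
Let $C$ be a curve with $C^2\ge0$ that is not contracted by any fibration. Then the curves disjoint from $C$ form a finite negative definite set. Consequently a curve is special if and only if it is negative or is contracted by a fibration.
\end{lemma}

\begin{proof}
Suppose that $D\ne0$ is effective and disjoint from $C$, with $D^2\ge0$. The Hodge Index Theorem makes $D$ proportional to $C$, contrary to Lemma~\ref{fib}. Thus every finite set of curves disjoint from $C$ is negative definite, and has fewer than $\rho(X)$ elements. Conversely, negative curves are special by Lemma~\ref{contract}, and components of fibres are clearly special.
\end{proof}

Every special curve $N$ thus satisfies $N^2\le0$. By adjunction there is a constant $\alpha_X$ with
\begin{equation}\label{low}
p_a(N)\le\alpha_X\deg N .
\end{equation}
Let $\Lambda(X)\subset\NS(X)_{\mathbb R}$ be the set of limits of the classes $N/\deg N$ along sequences of distinct special curves. Such a limit $L$ is nef and satisfies $L^2=0$ and $H\cdot L=1$. The pseudo-effective classes of degree one form a compact set, so $\Lambda(X)$ is empty exactly when there are finitely many special curves.

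\begin{definition}
The surface $X$ is \emph{borderline} if $\Lambda(X)$ consists of a single class and this class is not rational.
\end{definition}

A surface with a fibration is never borderline. Neither is a surface with finitely many negative curves, such as a Mori dream surface.

\section{The set of special curves is finite}\label{finite}

\begin{lemma}\label{prescribe}
Let $D$ be a reduced divisor on a surface $X$ and let $S\subset D$ be a finite set of points. Suppose that the components of $D$ disjoint from $S$ form a negative definite set. Then there is a curve $C\not\subset D$ with $C\cap D=S$.
\end{lemma}

\begin{proof}
Let $X\to\bar X$ contract the components disjoint from $S$. This is an isomorphism near $S$. Let $\bar D$ be the reduced image of $D$, which may have isolated points, and let $D_1,\dots,D_n$ be its one-dimensional components. Fix a very ample line bundle $A$ on $\bar X$.

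Let $P\in S$, and let $g_i$, for $i\in I$, be local equations of the components through $P$. Choose $h\in\fm_P$ vanishing on none of them, let $t_i$ be its intersection number with $D_i$ at $P$, and put $t=\prod t_i$. For positive integers $n_i$, the function
\[
\sum_{i\in I}h^{n_i}\prod_{j\in I,\ j\ne i}g_j^{\,t}
\]
defines an effective Cartier divisor on $\bar D$ supported at $P$. Its degree on $D_i$ is $n_it_i+t\sum_{j\ne i}(D_i\cdot D_j)_P$. So the degrees on the $D_i$, for $i\in I$, can be chosen independently among all large multiples of $t$.

For $m$ large and divisible, give each point of $S\cap D_i$ the degree $m(A\cdot D_i)/\#(S\cap D_i)$ on $D_i$. We obtain an effective Cartier divisor on $\bar D$ with support $S$ that is numerically equivalent to $A^m|_{\bar D}$. By (T), after replacing $m$ by a multiple, $A^m|_{\bar D}$ has a section with zero set $S$. Passing to a further multiple, we may assume that it extends to a section $s$ on $\bar X$ and that $\mathcal I_{\bar D}\otimes A^{m-1}$ is globally generated.

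The linear system spanned by $s$ and ${\rm H}^0(\bar X,\mathcal I_{\bar D}\otimes A^m)$ embeds $\bar X\setminus\bar D$. Its general member meets $\bar D$ exactly in $S$, and it is irreducible by Bertini's theorem~\cite[Th\'eor\`eme~6.3]{Jo}. The preimage in $X$ of its support is the required curve.
\end{proof}

By Lemma~\ref{describe}, a surface has finitely many special curves if and only if it has no fibration and finitely many negative curves.

\begin{theorem}\label{flexible}
Let $X$ and $Y$ be surfaces with finitely many special curves. Let $D\subset X$ and $D'\subset Y$ be reduced divisors containing all the negative curves. A homeomorphism $\psi\colon D\to D'$ extends to a homeomorphism $X\to Y$ if and only if it induces a bijection between the negative definite sets of curves.

In particular, $X$ and $Y$ are homeomorphic if and only if the unions of their negative curves admit a homeomorphism matching the negative definite sets.
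\end{theorem}

\begin{proof}
By Lemmas~\ref{contract} and~\ref{describe}, a finite set of curves on either surface is negative definite if and only if infinitely many curves are disjoint from its union. This proves necessity.

Conversely, let $C\not\subset D$ be a curve and put $S=C\cap D$. By Lemma~\ref{describe} the components of $D$ disjoint from $S$ form a negative definite set. Hence so do the components of $D'$ disjoint from $\psi(S)$. Lemma~\ref{prescribe} gives a curve $C'\not\subset D'$ with $C'\cap D'=\psi(S)$. Any bijection between the countably infinite sets of points of $C\setminus S$ and $C'\setminus\psi(S)$ extends $\psi$ to a homeomorphism $D\cup C\to D'\cup C'$. Neither $C$ nor $C'$ is negative, so the extension still satisfies the hypothesis.

The same step can be performed starting from a curve on $Y$. Both surfaces have countably many curves, and we exhaust them by alternating between the two. The result is a pair of bijections on points and on curves that preserve incidence.
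\end{proof}

\begin{cor}\label{wild}
A surface with finitely many special curves has a non-algebraic self-homeomorphism.
\end{cor}

\begin{proof}
Let $D$ be the union of the negative curves and let $P\notin D$. A general hypersurface section of large degree that is singular at $P$ is a curve $C$ with two branches at $P$. The transposition of $P$ with a smooth point of $C\setminus D$ is a homeomorphism of $C\cup D$, and it extends by Theorem~\ref{flexible}. Algebraic homeomorphisms preserve the number of branches of a curve at a point, so the extension is not algebraic.
\end{proof}

\section{Counting intersection points}\label{counting}

The topology records the number of points in which two curves meet, but not their intersection number. The two lemmas of this section serve to compare these quantities. Recall that if $v$ is a non-constant separable function on a smooth curve of genus $g$ and $S\subset\bP^1$ is finite, then the Riemann--Hurwitz formula gives
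\begin{equation}\label{RH}
\#v^{-1}(S)\ge(\#S-2)\deg v-(2g-2).
\end{equation}

\begin{lemma}\label{test}
For every surface $X$ and every $\alpha>0$ there are a reduced divisor $A$ and an integer $d_0$ with the following property. If $C$ is a curve with $\deg C>d_0$ and $p_a(C)\le\alpha\deg C$, then $C\not\subset A$ and $\deg C\le\#(C\cap A)$.
\end{lemma}

\begin{proof}
Choose a basis $x_0,\dots,x_n$ of ${\rm H}^0(X,H)$ such that $\{x_0=0\}$ is integral. Choose a finite set $S\subset k$ with $\#S\ge4\alpha+4$. Let $A$ be the union of the sections $\{x_j=\lambda x_0\}$ for $j\ge1$ and $\lambda\in S$.

Let $C$ be as in the statement, with $d=\deg C$ large. The functions $x_j/x_0$ generate $k(C)$, so one of them, say $v$, is non-constant and separable on $C$. The sections $x_0$ and $x_j$ have finitely many common zeros on $X$, and $C$ has multiplicity $O(\sqrt d)$ at each of them by~\eqref{genus}. Hence $\deg v=d-O(\sqrt d)\ge d/2$. From~\eqref{genus} and~\eqref{RH} we get
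\[
\#(C\cap A)\ge(2\alpha+1)d-(2g-2)-(p_a(C)-g)\ge d.\qedhere
\]
\end{proof}

For a curve $C$, let $\Delta_C$ be the effective divisor cut on its normalization by the partial derivatives of the local equations of $C$. Fix a positive integer $\kappa=\kappa_X$ such that $T_X(\kappa H)$ is globally generated.

\begin{lemma}\label{jac}
For every curve $C$ on $X$ we have $\deg\Delta_C\le C^2+\kappa\deg C$.
\end{lemma}

\begin{proof}
The differentials of the local equations define a non-zero section of $\nu^*\Omega_X(C)$ with zero divisor $\Delta_C$. Pairing it with a general section of $T_X(\kappa H)$ gives a non-zero section of $\nu^*\cO_X(C+\kappa H)$ that vanishes on $\Delta_C$.
\end{proof}

\section{Functions that are inseparable on the special curves}\label{insep}

In this section $Y$ is a surface over $k=\Fbar_p$ with infinitely many special curves, and $F=k(Y)$. If $Y$ has a fibration, we choose one and let $\cN$ be the set of its integral fibres. Otherwise we let $\cN$ be the set of negative curves; only finitely many of these have any given degree. In both cases, for every point $P$,
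\begin{equation}\label{small}
\mult_PN=o(\deg N)\qquad\text{as $N$ runs through $\cN$.}
\end{equation}
This is clear for fibres, and follows from~\eqref{genus} and~\eqref{low} for negative curves.

For $e\ge0$ set
\[
F_e=\{f\in F:\ f|_N\in k(N)^{p^e}\text{ for almost all }N\in\cN\},\qquad \cA_e=\cO_Y\cap F_e .
\]
The $F_e$ form a decreasing chain of fields with $F_0=F$ and $F_e^p\subset F_{e+1}$. The ringed space $Y_e=(Y,\cA_e)$ is the normalization of $(Y,\cO_Y^{p^e})$ in $F_e$, so it is a normal projective surface.

We call an integer $e\ge1$ \emph{active} if $F_e\not\subset F^p$. For such $e$, let $Z_e\subset Y$ be the set where the differentials of all local sections of $\cA_e$ vanish. It is a proper closed subset, and it increases with $e$. We say that a curve $C$ is an \emph{$e$-leaf} if $\ord_C$ takes the value $1$ on $F_e$.

\begin{lemma}\label{local}
Let $e$ be active and put $q=p^e$.
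\begin{enumerate}
\item For every $x\in F_e\setminus F^p$ we have $F_e=F^q(x)$. Hence $[F:F_e]=q$.
\item If $x,y$ are regular parameters at $P$ and $x\in F_e$, then $\cA_{e,P}=\cO_{Y,P}^q[x]$. This is a regular local ring with parameters $x,y^q$.
\item An $e$-leaf has a local equation in $\cA_{e,P}$ at every $P\notin Z_e$.
\item Almost all $N\in\cN$ are $e$-leaves.
\item Let $C\not\subset Z_e$ be a curve. If some element of $F_e$ has order $p^am'$ along $C$, with $p\nmid m'$ and $a<e$, then $C$ is an $(e-a)$-leaf.
\end{enumerate}
\end{lemma}

\begin{proof}
Complete $x$ to a $p$-basis $x,y$ of $F$. Then $y$ generates $F$ over $F^q(x)\subset F_e$, and it has degree $q$. If $F_e\ne F^q(x)$, then $y^{q/p}\in F_e$. This gives $y\in F_1$, and so $F_1=F$. That is impossible, because a finite set of affine coordinates on $Y$ generates $k(N)$ for almost all $N$. This proves (1).

The monomials $x^iy^j$ with $0\le i,j<q$ are a basis of $\cO_{Y,P}$ over $\cO_{Y,P}^q$, so (2) follows from (1). If $P\notin Z_e$, parameters as in (2) exist and $\cA_{e,P}$ is factorial. A generator of the prime ideal of an $e$-leaf in this ring has order one along the leaf and vanishes on no other curve through $P$. This proves (3).

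Now let $C$ be a curve through a point $P\notin Z_e$, and take $x$ as in (2). Let $s\le e$ be maximal with $x|_C\in k(C)^{p^s}$. The residue field of $\cA_e$ at the generic point of $C$ is $k(C)^q(x|_C)=k(C)^{p^s}$. Therefore the ramification index of $F/F_e$ along $C$ is $p^{e-s}$.

For fixed $x$, almost all $N\in\cN$ meet the open set where $x$ is regular and $dx\ne0$, and have $s=e$. This proves (4). In the situation of (5) we have $e-s\le a$, and the same computation for $F_{e-a}$ gives ramification index one.
\end{proof}

We now show that the sets $Z_e$ stabilize. We deal first with their isolated points, and then with their curves.

\begin{lemma}\label{pure}
If $e\ge1$ and $e+1$ is active, then every isolated point of $Z_{e+1}$ belongs to $Z_e$.
\end{lemma}

\begin{proof}
Suppose that $P\notin Z_e$ is isolated in $Z_{e+1}$. Take $x,y$ as in Lemma~\ref{local}(2) and put $z=y^{p^e}$. Near $P$, the surface $Y_e$ is smooth with \'etale coordinates $x,z$. Since $[F_e:F_{e+1}]=p$, the field $F_{e+1}$ is the kernel of a derivation $\theta=a\partial_x+b\partial_z$ of $F_e$, with $a,b\in\cA_{e,P}$ coprime.

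Let $Q\ne P$ be a point near $P$. There is $w\in\cA_{e+1,Q}$ whose differential on $Y$, which equals $(\partial_xw)\,dx$, is non-zero at $Q$. The relation $a\,\partial_xw=-b\,\partial_zw$ shows that $b(Q)=0$ would imply $a(Q)=0$. So $b$ has no zero in a punctured neighbourhood of $P$, and it is a unit. We may take $b=1$.

The derivation $\theta^p$ kills $F_{e+1}$ and $z$, so it is zero. It follows that $\theta$ kills
\[
w=\sum_{j=0}^{p-1}\frac{(-z)^j}{j!}\,\theta^j(x).
\]
Thus $w\in\cA_{e+1,P}$. Since $w\equiv x$ modulo $z$, its differential at $P$ is non-zero. This contradicts $P\in Z_{e+1}$.
\end{proof}

\begin{lemma}\label{degree}
Let $e$ be active and let $R$ be the reduced sum of the curves contained in $Z_e$. If $L$ is a limit of classes $N/\deg N$ for distinct $N\in\cN$, then $R\cdot L\le\kappa_Y$.
\end{lemma}

\begin{proof}
Let $N\in\cN$ be an $e$-leaf not contained in $R$. Let $P\in N$, let $f$ be an equation of $N$ at $P$, and put $\fp=f\cO_{Y,P}\cap\cA_{e,P}$. The ideal $\fp\cO_{Y,P}$ has zero set $N$ and order one along $N$. Hence $\fp\cO_{Y,P}=fJ$ for an ideal $J$ of finite colength. The ideal $J$ depends only on the class of $\fp$ in $\Cl(\cA_{e,P})$. In particular it is trivial unless $P$ is one of the finitely many singular points of $Y_e$.

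Because $\cO_Y^{p^e}\subset\cA_e$, every Weil divisor on $Y_e$ becomes Cartier after multiplication by $p^e$. Moreover $\Cl(Y_e)/p^e\Cl(Y_e)$ is finite. Indeed $\Cl(Y_e)$ is a quotient of the Picard group of a resolution, which is an extension of a finitely generated group by a divisible group. So only finitely many ideals $J$ occur at each singular point. There is therefore an integer $c$, independent of $N$ and $P$, with $\fm_P^c\subset J$.

Let $r$ be a local equation of $R$. The differential of every element of $\fp$ is divisible by $r$. For $h\in J$, write $fh=\sum\lambda_ig_i$ with $g_i\in\fp$. Along $N$ we then have $h\,df=\sum\lambda_i\,dg_i$, which is divisible by $r$. Thus, on the normalization of $N$, the pull-back of $R$ is at most $\Delta_N$ plus the divisors cut by the ideals $J$. Lemma~\ref{jac} gives
\[
R\cdot N\le N^2+\kappa_Y\deg N+c\sum_{P\in\Sing Y_e}\mult_PN .
\]
This holds for almost all $N\in\cN$. We conclude using $N^2\le0$ and~\eqref{small}.
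\end{proof}

\begin{prop}\label{stable}
If $Y$ is not borderline, then there is a proper closed subset $Z\subset Y$ containing $Z_e$ for every active $e$.
\end{prop}

\begin{proof}
Suppose that $\cN$ consists of fibres of $Y\to B$, and take $t\in k(B)\setminus k(B)^p$. Then $t$ lies in every $F_e$, and $t\notin F^p$ because $k(B)$ is algebraically closed in $F$. We let $Z$ be the complement of the open set where $t$ is regular and $dt\ne0$.

Suppose now that $Y$ has no fibration. Let $M$ be the sum of two distinct classes of $\Lambda(Y)$ if there are two, and its unique class otherwise. We claim that there is $\varepsilon>0$ such that $M\cdot C\ge\varepsilon$ for almost all curves $C$.

In the first case $M$ is nef and big. Hence $M-\varepsilon H$ is the class of an effective $\mathbb R$-divisor for some $\varepsilon>0$, and the claim follows. In the second case $M$ is rational, so it suffices to show that only finitely many curves are orthogonal to $M$. If there were infinitely many, two disjoint sets of $\rho(Y)$ of them would support non-zero effective divisors $D_1,D_2$ of non-negative square. By the Hodge Index Theorem both are proportional to $M$. Then $D_1\cdot D_2=0$, so their supports are disjoint, contrary to Lemma~\ref{fib}.

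The class $M$ is nef, so the claim and Lemma~\ref{degree} bound the number of curves in $Z_e$ independently of $e$. These curves are therefore the same for all large active $e$. By Lemma~\ref{pure} so are the sets $Z_e$.
\end{proof}

\section{The set of special curves is infinite}\label{infinite}

Let $\varphi\colon X\to Y$ be a homeomorphism, where $X$ is a surface over $k'=\Fbar_{p'}$ and $Y$ is a surface over $k=\Fbar_p$. Throughout this section we assume that $Y$ has infinitely many special curves and is not borderline. We keep the notation of Section~\ref{insep} for $Y$, and we write $C'=\varphi(C)$ for a curve $C\subset X$.

By a \emph{pencil} we mean a pencil of hyperplane sections of $X$ having an integral member. Its base locus is finite and almost all of its members are integral.

\begin{lemma}\label{count}
There is a constant $c_1$ such that $\#(C'\cap N)\le c_1\deg N$ for every integral hyperplane section $C$ of $X$ and every $N\in\cN$ other than $C'$.
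\end{lemma}

\begin{proof}
The curve $\varphi^{-1}(N)$ is special. Apply Lemma~\ref{test} on $X$ with $\alpha=\alpha_X$. Either $\deg\varphi^{-1}(N)\le d_0$, or
\[
\deg\varphi^{-1}(N)\le\#(N\cap\varphi(A))\le N\cdot\varphi(A).
\]
In both cases $\deg\varphi^{-1}(N)\le c_1\deg N$ for a suitable constant. Finally, $\#(C'\cap N)=\#(C\cap\varphi^{-1}(N))\le\deg\varphi^{-1}(N)$.
\end{proof}

\begin{lemma}\label{unit}
There is a constant $c_2$ with the following property. For every integral hyperplane section $C$ of $X$ with $C'\not\subset Z$, there is $e\ge0$ such that
\[
(C')^2\le2c_2\,p^e\deg C',
\]
and such that either $e=0$, or $e$ is active and $C'$ is an $e$-leaf.
\end{lemma}

\begin{proof}
Put $r=\rho(Y)+\deg X+1$ and $c_2=(r+1)c_1+2\alpha_Y$. It suffices to find $e$ as in the statement and $L\in\Lambda(Y)$ with
\begin{equation}\label{Ldeg}
C'\cdot L\le c_2p^e .
\end{equation}
Indeed the class $C'-(\deg C')L$ has degree zero, hence non-positive square. This says that $(C')^2\le2(C'\cdot L)\deg C'$.

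Choose a pencil containing $C$ whose base locus $B$ avoids the finite set $\varphi^{-1}(\Sing C')$. Let $C_1,\dots,C_r$ be further distinct integral members. Each $C_i'$ meets $C'$ exactly in $\varphi(B)$, which consists of at most $\deg X$ smooth points of $C'$. By the choice of $r$ there are integers $a_i$, not all zero, with
\[
\sum a_iC_i'\equiv0,\qquad \sum a_i(C_i'\cdot C')_P=0\quad\text{for all }P\in\varphi(B).
\]
By (T) a positive multiple of $\sum a_iC_i'$ is the divisor of a function $u\in F$. The restriction of $u$ to the normalization of $C'$ has neither zeros nor poles, so we may scale $u$ to have $u|_{C'}=1$. Write
\[
\divi(u)=D_0-D_\infty,\qquad \divi(u-1)=mC'+W-D_\infty,
\]
where $D_0$ and $D_\infty$ are the zero and polar divisors of $u$, the divisor $W$ is effective and does not contain $C'$, and $m\ge1$. Let $p^a$ be the largest power of $p$ dividing $m$.

Suppose first that $u\in F_j$ for all $j$. Write $u=u_0^{p^s}$ with $u_0\notin F^p$. Then $u_0$ also lies in every $F_j$, so all $j\ge1$ are active. By Lemma~\ref{local}(5), applied to $u-1$, the curve $C'$ is an $e$-leaf for every $e\ge1$. Inequality~\eqref{Ldeg} holds for large $e$.

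Otherwise let $j\ge0$ be maximal with $u\in F_j$. For infinitely many $N\in\cN$ we have $u|_N=v^{p^j}$ with $v$ non-constant and separable. Replacing $u$ by $u_0$ from the start, we may assume that $u\notin F^p$, so that $j$ is zero or active. Consider such a curve $N$, different from $C'$, from the $C_i'$ and from the components of $W$. Let $g$ be its geometric genus. The divisors $D_0$ and $D_\infty$ meet in a finite set, so~\eqref{small} gives
\[
p^j\deg v=D_\infty\cdot N-o(\deg N).
\]

We count the points of the normalization of $N$ at which $v\in\{0,1,\infty\}$. By Lemma~\ref{count} and~\eqref{genus}, at most $(r+1)c_1\deg N+p_a(N)-g$ of them lie over $C'\cup C_1'\cup\dots\cup C_r'$. At each of the others $u-1$ vanishes to order at least $p^j$. Their number is therefore at most
\[
\frac{W\cdot N}{p^j}=\frac{D_\infty\cdot N-m\,C'\cdot N}{p^j}.
\]
Substituting into~\eqref{RH} and using~\eqref{low}, we obtain
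\[
m\,C'\cdot N\le c_2\,p^j\deg N+o(\deg N).
\]
Divide by $\deg N$ and pass to a limit. This gives~\eqref{Ldeg} with $e=\max(j-a,0)$. If $e>0$, then $C'$ is an $e$-leaf by Lemma~\ref{local}(5).
\end{proof}

\begin{prop}\label{bounded}
The images under $\varphi$ of the integral members of a pencil have bounded degree.
\end{prop}

\begin{proof}
We may discard finitely many members. Let $C$ be an integral member with $C'\not\subset Z$. Put $\delta=\deg C'$ and take $e$ as in Lemma~\ref{unit}.

If $e=0$, then adjunction gives $p_a(C')\le\alpha\delta$ with $\alpha$ independent of $C$. Let $A$ and $d_0$ be given by Lemma~\ref{test} on $Y$. Either $\delta\le d_0$, or
\[
\delta\le\#(C'\cap A)=\#(C\cap\varphi^{-1}(A))\le\deg\varphi^{-1}(A).
\]

It remains to treat the members with $e\ge1$. If there are any, fix $x_1\in F_1\setminus F^p$ and an integer $n\ge2c_2+\kappa_Y+1$. Let $G\in|nH|$ be a general curve on $Y$. It is smooth, it is not contained in $Z$, it avoids the images of the base points, and $d(x_1|_G)\ne0$. Consider the finitely many points of $G$ that lie in $Z$, or at which $x_1$ is not regular, or at which $d(x_1|_G)$ vanishes. Each lies on the image of only one member. We may therefore assume that $C'\ne G$ and that $C'$ avoids these points.

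Put $q=p^e$. Let $P\in C'\cap G$, and let $y$ be an equation of $G$ at $P$. Since $P\notin Z_e$, there is $x\in\cA_{e,P}$ vanishing at $P$ with $dx\ne0$ at $P$. We have $x\in\cA_{1,P}=\cO_{Y,P}^p[x_1]$, so $dx$ is a multiple of $dx_1$. Hence $x,y$ are regular parameters.

By Lemma~\ref{local}, the curve $C'$ has an equation $f\in k[[x,y^q]]$ at $P$. The order of $f(x,0)$ is $i_P=(C'\cdot G)_P$. Thus $\partial_yf=0$, while $f$ and $\partial_xf$ both lie in the ideal $(x^{i_P-1},y^q)$. The part of $\Delta_{C'}$ over $P$ therefore has degree
\[
\dim_kk[[x,y]]/(f,\partial_xf)\ge q\,(i_P-1).
\]
Summing over $P$ and using Lemmas~\ref{jac} and~\ref{unit}, we find
\[
q\bigl(n\delta-\#(C'\cap G)\bigr)\le(C')^2+\kappa_Y\delta\le q\,(2c_2+\kappa_Y)\,\delta .
\]
The factor $q$ cancels, and $\delta\le\#(C'\cap G)=\#(C\cap\varphi^{-1}(G))\le\deg\varphi^{-1}(G)$.
\end{proof}

\begin{lemma}\label{pencil}
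Consider a pencil with base locus $B$. The relation of lying on the image of the same member is a constructible equivalence relation on the points of $Y\setminus\varphi(B)$.
\end{lemma}

\begin{proof}
Let $\tilde Y\to Y$ be a sequence of blow-ups at points over $\varphi(B)$. By Proposition~\ref{bounded}, the strict transforms of the images of the integral members lie in finitely many numerical classes. A class $\xi$ containing infinitely many of them has $\xi^2\ge0$. Choose $\tilde Y$ and $\xi$ with $\xi^2$ minimal.

Suppose that $\xi^2>0$. Then one of these curves of class $\xi$ meets all the others, and it does so in its finitely many points over $\varphi(B)$. So infinitely many of them pass through one point. Blowing up this point contradicts minimality. Hence $\xi^2=0$ and the curves are pairwise disjoint. By Lemma~\ref{fib} there is a fibration $\pi$ of $\tilde Y$ whose fibre class is proportional to $\xi$.

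Let $R$ be the strict transform of the image of any component of any member. It has finitely many points over $\varphi(B)$, so it is disjoint from one of our curves of class $\xi$. Thus $\pi$ contracts $R$. Almost all fibres of $\pi$ are irreducible. It follows that, outside the images of finitely many members, the relation is that of lying in the same fibre of $\pi$. The finitely many remaining equivalence classes are locally closed.
\end{proof}

We use the following theorem of Poizat~\cite[Theorem~4.15]{Po}: an infinite field interpretable in an algebraically closed field $k$ is definably isomorphic to $k$. Here definable means constructible. An interpretable field is a quotient of a constructible set by a constructible equivalence relation, with field operations whose graphs lift to constructible sets.

\begin{theorem}\label{rigid}
Let $Y$ be a surface that has a fibration or infinitely many negative curves, and that is not borderline. Then every homeomorphism $\varphi\colon X\to Y$ from a surface $X$ is algebraic. In particular $X$ and $Y$ have the same characteristic.
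\end{theorem}

\begin{proof}
Choose a general basis $x_0,\dots,x_n$ of ${\rm H}^0(X,H)$. The sections $\{x_0=0\}$ and $\{x_1=0\}$ are integral, and $x_0,x_1,x_j$ have no common zero for each $j\ge2$. Let $V\subset Y$ be the image of $\{x_0\ne0\}$. On the points of $V$ define the $k'$-valued functions $g_j=(x_j/x_0)\circ\varphi^{-1}$. For $j\ge2$ the map $(g_1,g_j)$ is surjective onto $(k')^2$.

Let $h$ be one of the functions $g_j$ or $g_1+g_2$, or the function $g_2/g_1$ on $\{g_1\ne0\}$. By Lemma~\ref{pencil}, the relation $h(y)=h(y')$ is constructible. We claim that the relation $h(y)=g_1(y')$ is constructible too. The set $T=\{h=g_1\}$ is locally closed, being the image under $\varphi$ of a locally closed set. By the surjectivity above, $g_1$ takes every non-zero value on $T$. So for non-zero values the relation holds if and only if there is $y''\in T$ with $h(y'')=h(y)$ and $g_1(y'')=g_1(y')$. The value zero contributes a product of locally closed sets. This proves the claim.

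The function $g_1$ identifies $k'$ with the quotient of $V$ by a constructible equivalence relation. By the claim, the triples $(g_1,g_2,g_1+g_2)$ and $(g_1,g_2/g_1,g_2)$ show that addition and multiplication are definable. Poizat's theorem gives a definable isomorphism of fields $\sigma\colon k'\to k$. Every $\sigma\circ g_j$ then has constructible graph. Regarding $X$ as a surface over $k$ by means of $\sigma$, we see that $\varphi^{-1}|_V$ has constructible graph.

On a dense open set, the composite of $\varphi^{-1}$ with some Frobenius morphism $X\to X^{(q)}$ is therefore a morphism. It is injective, hence dominant and purely inseparable. Let $X'$ be the normalization of $X^{(q)}$ in $k(Y)$. It has the same perfection as $X$. The homeomorphism $\chi\colon Y\to X'$ induced by $\varphi^{-1}$ agrees on a dense open set $U$ with a birational map $\psi$.

In fact $\psi(y)=\chi(y)$ at every point $y$ where $\psi$ is defined. If not, choose a curve $C$ through $y$ that meets $U$ and avoids $\chi^{-1}(\psi(y))$. The closed set $\chi(C)$ contains $\psi(C\cap U)$, and so it contains $\psi(y)$, a contradiction. The same argument applies to $\psi^{-1}$. Thus neither $\psi$ nor $\psi^{-1}$ contracts a curve, and the closure of the graph of $\psi$ is finite and birational over both $Y$ and $X'$. These are normal, so $\psi$ is an isomorphism, and it equals $\chi$.
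\end{proof}

Together with Corollary~\ref{wild}, this gives the following dichotomy.

\begin{cor}
For a surface that is not borderline, the following are equivalent:
\begin{enumerate}
\item every homeomorphism between it and any surface is algebraic;
\item each of its self-homeomorphisms is algebraic;
\item it has a fibration or infinitely many negative curves.
\end{enumerate}
\end{cor}

\begin{remark}
The assumption that $Y$ is not borderline entered only through Proposition~\ref{stable}. Theorem~\ref{rigid} therefore also holds for a borderline surface, unless every $e$ is active and the sets $Z_e$ contain infinitely many curves in all.
\end{remark}

\section{An example without fibrations}\label{example}

Let $p\equiv1\pmod5$, and let $A$ be the Jacobian over $\Fbar_p$ of the curve $y^2=x^5+1$, with a symmetric theta divisor $\Theta$. This is the reduction of an abelian surface with a primitive CM type for $\bQ(\zeta_5)$, at a completely split prime. By the Shimura--Taniyama formula no power of its Frobenius lies in a proper subfield of $\bQ(\zeta_5)$. Tate's theorem~\cite{Ta} then gives $\operatorname{End}(A)=\bZ[\zeta_5]$. Hence $\NS(A)_\bQ$ consists of classes $L_t$ indexed by $t\in\bQ(\sqrt5)$, with $L_1=\Theta$ and $L_t^2=2\operatorname{Nm}(t)$. Let $Y$ be the blow-up of $A$ at the origin, and let $E$ be the exceptional curve.

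\begin{prop}
Neither $A$ nor $Y$ has a fibration. The surface $A$ is homeomorphic to the projective plane over $\Fbar_\ell$ for every prime $\ell$. Every homeomorphism from a surface to $Y$ is algebraic.
\end{prop}

\begin{proof}
The prime $2$ is inert in $\bQ(\sqrt5)$, so non-zero norms have even $2$-adic valuation. Thus $(L_t-mE)^2=2\operatorname{Nm}(t)-m^2$ vanishes on no non-zero rational class, and there are no fibrations. An abelian surface has no negative curves, so Theorem~\ref{flexible} gives the second assertion.

The even sections of $4\Theta$ form a space of dimension $10$. Vanishing to order $6$ at the origin imposes $1+3+5$ conditions on them. So there is an effective divisor $D$ of class $4\Theta-6E$ on $Y$; this use of even sections follows~\cite{Bau}. As $D^2=-4$ and $D\cdot E>0$, some component $N\ne E$ of $D$ is negative. Its class is $L_t-mE$ with $t\ne0$.

The unit $\epsilon=(1+\sqrt5)/2$ acts on $Y$. The images of $N$ under its powers are negative curves of classes $L_{\epsilon^{2n}t}-mE$, for $n\in\bZ$. Their rays have different limits as $n\to+\infty$ and as $n\to-\infty$. Hence $Y$ has infinitely many negative curves and is not borderline, and Theorem~\ref{rigid} applies.
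\end{proof}

\end{document}
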